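# Néron models of semi-abelian varieties over normal schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cornut constructed a Néron model of $\mathbb G_m$ over Prüfer schemes. We prove that the generic fibre of a nonzero semi-abelian scheme over an integral scheme $S$ has a Néron model if and only if $S$ is normal. In characteristic zero we also remove every hypothesis on the reduction. Over an excellent normal $\mathbb Q$-scheme, a semi-abelian variety has a Néron model if and only if a reflexive sheaf, computed in codimension one, is locally free. In particular, Néron models always exist over smooth surfaces in characteristic zero. This fails in dimension three and in characteristic $p$.

## 1. Introduction

Let $S$ be an integral scheme with function field $K$, and let $G$ be a semi-abelian variety over $K$. A *Néron model* of $G$ is a smooth algebraic space $N\to S$ with $N_K=G$ such that
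$$N(T)\longrightarrow G(T_K)$$
is bijective for every smooth $S$-scheme $T$. As in [HMOP] and [Ki], $N$ need not be separated or quasi-compact.

One can also start from a smooth group $\mathcal G_U$ over a dense open $U\subset S$ and use $T_U$ in place of $T_K$. We then speak of a Néron model of $\mathcal G_U$. For an abelian scheme over a regular $U$ the two notions agree, by [BLR, 8.4/6].

### Previous results

Over discrete valuation rings, Néron models exist by the work of Néron and Raynaud [BLR]. Beyond Dedekind schemes, the best existence results known to me are the following.

* Cornut [Co] constructs a smooth group scheme $\mathbb G^{lft}_{m,S}$ over any $S$. For integral *Prüfer* $S$ (all local rings are valuation rings), he proves that it is a separated Néron model of $\mathbb G_m$. In his terminology, the Néron property says that every smooth morphism to $S$ is *convex*.
* Kaib and Werner [KW] construct Néron models of semi-abelian varieties with semi-abelian reduction over henselian valuation rings whose residue fields at all non-generic points are algebraically closed. They also prove a marked Néron mapping property for semi-abelian schemes over normal bases.
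* Over higher-dimensional bases, separated Néron models exist only under restrictive conditions (Holmes [Ho], Orecchia [Or]). Without separatedness, they exist for Jacobians of nodal curves over excellent regular bases (Poiret [Po]) and over log regular bases (Holmes–Molcho–Orecchia–Poiret [HMOP]). They also exist for the abelian schemes attached to projective Lagrangian fibrations that have no nowhere reduced fibre (Kim [Ki]).

### New results

The first theorem needs no finiteness hypothesis on $S$.

**Theorem A.** *Let $\mathcal G$ be a semi-abelian scheme of positive relative dimension over an integral scheme $S$, and put $G=\mathcal G_K$.*

1. *$G$ has a Néron model $N$ over $S$ if and only if $S$ is normal.*
2. *In that case there is an exact sequence $0\to\mathcal G\to N\to\Phi\to0$, where $\Phi$ is étale over $S$ with stalks $G(\operatorname{Frac}\mathcal O^{sh}_{S,s})/\mathcal G(\mathcal O^{sh}_{S,s})$. If $S$ is Prüfer, $N$ is separated.*
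3. *If $S$ is normal, $\mathcal G_U$ has a Néron model over $S$ for every dense open $U$.*

This extends the existence statements of [Co], [KW], [Po] and [HMOP] to all semi-abelian schemes over all normal bases. Algebraic spaces are unavoidable, even for $\mathbb G_m$ (Example 7.1). We also obtain converses to Cornut's theorem.

**Corollary B.** *Let $S$ be integral.*

1. *$\mathbb G_m$ has a Néron model if and only if $S$ is normal. It has a separated one if and only if $S$ is Prüfer.*
2. *Every smooth morphism to $S$ is convex if and only if $S$ is normal and $(\operatorname{Frac}\mathcal O^{sh}_{S,s})^\times=K^\times\cdot(\mathcal O^{sh}_{S,s})^\times$ for all $s\in S$.*

Our main result allows arbitrary reduction. Suppose that $S$ is normal and noetherian. For a point $p$ of codimension one, let $N_p$ be the Néron model of $G$ over $\mathcal O_{S,p}$. For nonempty open $V\subset S$ put
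$$\mathfrak n_G(V)=\{v\in\operatorname{Lie}G:\ v\in\operatorname{Lie}N_p\text{ for all }p\in V\text{ of codimension one}\}.$$
This defines a coherent reflexive sheaf (§2).

**Theorem C.** *Let $S$ be a noetherian, excellent, normal, integral $\mathbb Q$-scheme, and let $G$ be any semi-abelian variety over $K$. Then $G$ has a Néron model over $S$ if and only if $\mathfrak n_G$ is locally free. In that case the Lie algebra of the Néron model is $\mathfrak n_G$.*

**Corollary D.** *For $S$ and $G$ as in Theorem C, a Néron model exists in each of the following cases.*

1. *$S$ is regular of dimension at most $2$.*
2. *$S$ is locally factorial and $\dim G=1$.*
3. *There are homomorphisms $G\to G'\to G$ whose composite is multiplication by a nonzero integer, where $G'$ is a semi-abelian variety with a Néron model.*
4. *$S$ is regular and $G$ extends to an abelian scheme on the complement of a normal crossings divisor. No condition on the monodromy is needed.*

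Case 1 fails in dimension $3$ and in characteristic $p$ (Examples 7.2 and 7.3).

## 2. Preliminaries

A *semi-abelian scheme* is a smooth, separated, finitely presented commutative group scheme whose fibres are extensions of abelian varieties by tori. Algebraic spaces are as in [St].

Let $\mathrm{Sm}_S$ be the category of smooth $S$-schemes with the étale topology, and let $\mathcal N$ be the sheaf $T\mapsto G(T_K)$ on it. If $S$ is normal, every $T\in\mathrm{Sm}_S$ is a disjoint union of normal integral schemes.

A Néron model $N$ is unique and is a commutative group. By uniqueness, its existence is Zariski local on $S$. Since $N$ is locally of finite presentation, $N(B)=G(B_K)$ whenever $B$ is a filtered colimit of smooth algebras over an affine open of $S$. In particular, Néron models commute with localization at a point.

Over a discrete valuation ring, every semi-abelian variety has a Néron model, which is a separated scheme [BLR, 10.2/2]. The next lemma is standard; compare [BLR, 7.4/3].

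**Lemma 2.1.** *If $\mathcal G$ is semi-abelian over a discrete valuation ring, the map $u:\mathcal G\to N$ to the Néron model of its generic fibre is an open immersion.*

*Proof.* Pass to the strict henselization, with residue field $k$, and take a prime $\ell$ invertible in $k$. The groups $\mathcal G[\ell]$ and $N[\ell]$ are étale and separated, and $u$ is generically an isomorphism. So $u$ is injective on $\mathcal G[\ell](\bar k)$. A positive-dimensional subgroup of a semi-abelian variety has nonzero $\ell$-torsion, so $\ker u_k$ is finite. Now apply Zariski's main theorem. ∎

Let $S$ be normal and noetherian. Since $G$ spreads out to a semi-abelian scheme over a dense open, Lemma 2.1 shows that all but finitely many of the lattices $\operatorname{Lie}N_p$ come from one vector bundle on that open. Hence $\mathfrak n_G$ is coherent and reflexive, with stalks $\operatorname{Lie}N_p$ in codimension one.

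If a Néron model $N$ exists, then $\operatorname{Lie}N=(0^*\Omega_{N/S})^\vee$ is locally free and has the same stalks in codimension one. So it equals $\mathfrak n_G$. **This proves the "only if" part of Theorem C and its last assertion**, in any characteristic.

## 3. Proof of Theorem A

### 3.1. Extending morphisms

In §§3.1–3.2, $S$ is normal. The following lemma is a form of the marked mapping property of Kaib–Werner [KW]. We include a proof.

**Lemma 3.1.** *Let $T\to S$ be smooth with a section $\sigma$, and let $g\in G(T_K)$ satisfy $g\circ\sigma_K=0$. Then $g$ extends to a morphism to $\mathcal G$ on an open neighbourhood of $\sigma(S)$.*

*Proof.* Extensions are unique, so we may assume that $S=\operatorname{Spec}A$ and $T$ are affine.

Write $A$ as the filtered union of its normal finitely generated subrings $A_i$. The data descend to some $A_i$, with $\mathcal G$ descending to a smooth separated commutative group of finite type. The set of points where its fibre is semi-abelian is ind-constructible, because an extension of an abelian variety by a torus spreads out. By [EGA, IV, 8.3.4], all fibres are semi-abelian once $i$ is large. So we may assume that $A$ is noetherian. We may then assume that $A$ is local with closed point $s$, and that $T$ is integral.

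Put $B=\mathcal O_{T,\sigma(s)}$. Its completion along $\sigma$ is a power series ring $A[[t]]=A[[t_1,\dots,t_n]]$, which is faithfully flat over $B$. Let $\operatorname{Spec}C\subset\mathcal G$ be an affine open containing the zero section. For $c\in C$, the rational function $\varphi=g^*c$ is regular at $\sigma_K$, so it has a Taylor series in $K[[t]]$.

Let $p\subset A$ be a prime of height one. Then $g$ extends to a morphism $T_{A_p}\to N_p$ sending $\sigma$ to $0$. By Lemma 2.1, $\varphi$ is regular at $\sigma(p)$, so its Taylor coefficients lie in $A_p$. Since $A$ is normal, they lie in $A$.

Write $\varphi=b/b'$ with $b,b'\in B$. Then $b\in b'A[[t]]\cap B=b'B$. Thus $g^*C\subset B$, and $g$ extends near $\sigma(s)$. ∎

Let $U$ denote either $\operatorname{Spec}K$ or a dense open of $S$.

**Lemma 3.2.** *Let $T\in\mathrm{Sm}_S$ and $g\in\mathcal G(T_U)$. Étale locally on $T$, the map $T\to S$ factors through an étale $S$-scheme $V$, and $g=h+m$ with $h\in\mathcal G(T)$ and $m\in\mathcal G(V_U)$.*

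*Proof.* We may assume that $T$ is integral. Apply Lemma 3.1 over the normal base $T$ to the projection $p_1:T\times_ST\to T$ and its diagonal section. We get an open $E\subset T\times_ST$ containing the diagonal and a morphism $\delta:E\to\mathcal G$ that equals $gp_2-gp_1$ generically, hence on $E_U$.

Let $t\in T$ lie over $s$, and let $k$ be a separable closure of $k(s)$. Choose a geometric point $\bar t$ over $t$ with values in a field $\Omega\supset k$. The condition $(t_1,\bar t)\in E$ on $t_1$ defines a nonempty open of $T_\Omega$. As $T_k$ is smooth, this open contains a $k$-point. That point extends to an $S$-morphism $\sigma:V\to T$ from an étale neighbourhood $V$ of $s$.

The open $(\sigma\times1)^{-1}E\subset V\times_ST$ is an étale neighbourhood of $t$. On it, $g=\delta\circ(\sigma\times 1)+g\sigma$. ∎

### 3.2. The construction

We glue translates of $\mathcal G$. This is an étale version of the construction in [Co], which goes back to Grothendieck [SGA7, VIII, §6]. Translates are also glued in [Ki].

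Every sheaf on the small étale site of $S$ is represented by an étale algebraic space over $S$. Let $M$ represent $V\mapsto\mathcal G(V_U)$, and let $M_0\subset M$ be the open subgroup representing $V\mapsto\mathcal G(V)$. There is an evaluation homomorphism $M_0\to\mathcal G$. Put
$$N=(\mathcal G\times_SM)/M_0,$$
where $M_0$ is embedded by $m\mapsto(m,-m)$.

This is the quotient by a free action of an étale group. So $N$ is an algebraic space [St, 06PH], and it is smooth over $S$. There is an exact sequence
$$0\to\mathcal G\to N\to\Phi\to0,\qquad \Phi=M/M_0 .$$
Since $\Phi_U=0$, we have $N_U=\mathcal G_U$.

The map of sheaves $N(T)\to\mathcal G(T_U)$ on $\mathrm{Sm}_S$ is an epimorphism by Lemma 3.2. For injectivity, let $n\in N(T)$ vanish on $T_U$. Étale locally we can write $n=h+m$ with $h\in\mathcal G(T)$ and $m\in M(V)$, where $V$ is étale over $S$ and $T\to V$ is smooth and surjective. Then $m=-h$ on $T_U$. Since $T\to V$ has sections étale locally, $m\in M_0(V)$. Hence $n\in\mathcal G(T)$, and $n=0$ because $\mathcal G$ is separated.

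This proves existence in (1), the exact sequence in (2), and (3).

Now take $U=\operatorname{Spec}K$. For $V$ connected and étale over $S$, and $m\in G(V_K)$, consider the map $\mathcal G_V\to N$, $h\mapsto h-m$. These maps form an étale cover of $N$. The preimage of the zero section is the graph of the rational section $m$ over its domain of definition. Therefore:

$(*)$ *$N$ is separated if and only if each of these graphs is closed in $\mathcal G_V$.*

Suppose that $S$ is Prüfer. Then so is $V$ [St, 0ASJ]. Let $z$ be a point of the reduced closure of the graph, lying over $v\in V$. Its local ring is a subring of the function field of $V$ that dominates the valuation ring $\mathcal O_{V,v}$, so it equals $\mathcal O_{V,v}$. Thus $m$ is defined at $v$ with value $z$. By $(*)$, $N$ is separated.

### 3.3. Normality is necessary

Let $S$ be integral and suppose that $G$ has a Néron model $N$. We may assume that $S=\operatorname{Spec}A$ is local. Let $\tilde A$ be the normalization of $A$, let $A'=A^{sh}$, and let $d=\dim G>0$.

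Let $B$ be the strict henselization of $N$ at the origin of the closed fibre. The zero section gives an augmentation $B\to A'$ with kernel $I$, and $I/I^2$ is a free $A'$-module of rank $d$. By §2,
$$N(B)=G(B_K),\qquad N(A')=G(A'_K).$$
Let $z\in N(B)$ be the tautological point.

Put $\tilde B=B\otimes_A\tilde A\subset B_K$. It is integral over $B$, so $(\tilde B,I\tilde B)$ is a henselian pair [St, 09XK]. Choose étale coordinates $c=(c_1,\dots,c_d)$ on $\mathcal G$ near the zero section, vanishing on that section. They give a bijection
$$c:\ \Gamma:=\ker\big(\mathcal G(\tilde B)\to\mathcal G(\tilde B/I\tilde B)\big)\ \xrightarrow{\ \sim\ }\ (I\tilde B)^{\oplus d}.$$

The augmented algebra $B$ is a filtered colimit of augmented smooth algebras over étale $A$-algebras. Apply Lemma 3.1 at a finite stage, after base change to $\tilde A$. It shows that $z\in G(B_K)$ extends to a neighbourhood of $V(I\tilde B)$ in $\operatorname{Spec}\tilde B$. The only such neighbourhood is the whole spectrum, so $z\in\Gamma$.

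Let $a\in\tilde A$, and define $z'\in\Gamma$ by $c(z')=a\,c(z)$. Regard $z'$ as an element of $G(B_K)=N(B)$. It vanishes modulo $I$, because $N(A')=G(A'_K)$. So both $z$ and $z'$ induce $A'$-linear maps
$$0^*\Omega_{N/A}\otimes_AA'\longrightarrow I/I^2 .$$
The first is an isomorphism. After tensoring with $K$, the second is $a$ times the first. Hence multiplication by $a$ preserves the nonzero free $A'$-module $I/I^2$. So $a\in A'\cap K=A$, by faithful flatness. Thus $A$ is normal, and Theorem A is proved. ∎

## 4. Proof of Corollary B

(1) By Theorem A, it remains to show that a normal $S$ is Prüfer if $N$ is separated. Let $(A,\mathfrak m)$ be a local ring of $S$, and let $f\in K^\times\setminus A^\times$. By $(*)$, the closure $\operatorname{Spec}A[f,f^{-1}]$ of the graph of $f$ in $\mathbb G_{m,A}$ misses the closed fibre. So $1\in\mathfrak mA[f,f^{-1}]$, and $f$ is a root of a polynomial over $A$ with a unit coefficient. For a normal local domain this implies $f\in A$ or $f^{-1}\in A$ [Ka, Theorem 67].

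(2) All smooth morphisms are convex exactly when $\mathbb G^{lft}_{m,S}$ is a Néron model. This forces $S$ to be normal. For normal $S$, the Néron property gives a homomorphism $\mathbb G^{lft}_{m,S}\to N$ that is the identity on $\mathbb G_{m,S}$. On the stalks of the étale quotients it induces the natural injections
$$K^\times/\mathcal O_{S,s}^\times\ \hookrightarrow\ (\operatorname{Frac}\mathcal O^{sh}_{S,s})^\times/(\mathcal O^{sh}_{S,s})^\times .$$
It is an isomorphism if and only if all of these are surjective. ∎

## 5. Charts

In §§5–6 we prove the "if" part of Theorem C. The problem is local. So let $S=\operatorname{Spec}A$, with $A$ an excellent normal domain containing $\mathbb Q$, and suppose that $\mathfrak n=\mathfrak n_G(S)$ is free of rank $d$. There is now no group scheme to start from, so we construct an étale atlas of $N$ directly.

Let $T\in\mathrm{Sm}_S$ and $g\in\mathcal N(T)$. Trivialize the tangent bundle of $G$ by translations. The differential of $g$ is then a map $\mathcal T_{T_K/K}\to\operatorname{Lie}G\otimes\mathcal O_{T_K}$.

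Every codimension one point of $T$ lies over a point of $S$ of codimension at most one, and $g$ extends to $T_{A_p}\to N_p$ for each $p$ of height one. Since $T$ is normal, the differential extends to
$$dg:\mathcal T_{T/S}\longrightarrow\mathfrak n\otimes_A\mathcal O_T .$$

**Definition.** A *chart* is a pair $(X,x)$, with $X$ a smooth affine $S$-scheme and $x\in\mathcal N(X)$, such that $dx$ is an isomorphism. In particular $x:X_K\to G$ is étale.

Over a $\mathbb Q$-algebra, the formal completion of a smooth commutative group is functorially isomorphic to that of its Lie algebra, by the logarithm.

Let $R\supset A$ be a domain with fraction field $L$. Let $b\in T(R)$ be such that the completion of $T_R$ along $b$ is $\operatorname{Spf}R[[t]]$, where $t$ is a tuple of variables. Put
$$\ell_{g,b}=\log\big(g-g(b)\big)\in\mathfrak n\otimes_AL[[t]].$$
This series has constant term zero, and its differential $dg$ has coefficients in $R$. Since $R\supset\mathbb Q$,
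$$\ell_{g,b}\in\mathfrak n\otimes_AR[[t]].\tag{1}$$
If $(X,x)$ is a chart and $a\in X(R)$, the linear part of $\ell_{x,a}$ is invertible. So the $d$ components of $\ell_{x,a}$ are formal coordinates on $X_R$ along $a$.

**Lemma 5.1.** *Let $(X,x)$ be a chart, let $T\in\mathrm{Sm}_S$ be affine, and let $g\in\mathcal N(T)$. The sheaf $X\times_{\mathcal N}T$ on $\mathrm{Sm}_S$ is represented by an étale $T$-scheme $W$ with $W_K=X_K\times_GT_K$.*

*Proof.* The scheme $X_K\times_GT_K$ is closed in $(X\times_ST)_K$ and étale over $T_K$. Let $Z$ be the normalization of its closure in $X\times_ST$. By excellence, $Z$ is finite over $X\times_ST$. Its generic fibre is $Z_K=X_K\times_GT_K$. Finiteness gives the following lifting property:

$(**)$ *If $E$ is normal, integral and dominant over $S$, every $S$-morphism $E\to X\times_ST$ whose generic fibre factors through $Z_K$ lifts uniquely to $Z$.*

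Let $W\subset Z$ be the open set where $Z\to T$ is étale. It contains $Z_K$. By $(**)$, it suffices to show that every $S$-morphism $c:\operatorname{Spec}R\to Z$, with $R$ a domain smooth over $A$, lands in $W$.

Let $a\in X(R)$ and $b\in T(R)$ be the projections of $c$. After localizing $R$, we may write the completion of $T_R$ along $b$ as $\operatorname{Spf}R[[t]]$. Put $E=\operatorname{Spec}R[[t]]$. The natural map $\beta:E\to T$ is regular, because completion maps of excellent rings are regular [EGA, IV, 7.8.3(v)]. In particular $E$ is normal.

By (1), the series $\ell_{x,a}^{-1}\circ\ell_{g,b}$ defines a morphism $h:E\to X$ that restricts to $a$ on $t=0$. Since $x(a)=g(b)$, the morphisms $xh$ and $g\beta$ agree on $\operatorname{Spec}L[[t]]$. That scheme dominates the integral scheme $E_K$, so they agree on $E_K$. By $(**)$, the pair $(h,\beta)$ lifts to $e:E\to Z$, and $e$ restricts to $c$ on $t=0$.

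The scheme $Z\times_TE$ is noetherian. It is normal because $\beta$ is regular. The map $e$ gives a section of $Z\times_TE\to E$, which is a closed immersion. Over $E_K$ this section is also open, because $Z_K\to T_K$ is étale. So its image is an irreducible component of $Z\times_TE$. By normality, the section is an open immersion.

Thus $Z\times_TE\to E$ is étale along this section. Since $\beta$ is flat, $Z\to T$ is étale at every point of $e(E)$ [EGA, IV, 17.7.1]. These points include the image of $c$. ∎

The next lemma ensures that gluing the charts gives a space and not a stack.

**Lemma 5.2.** *Let $(X,x)$ be a chart, and let $R$ be a local ring of a smooth $S$-scheme, with fraction field $L$. If $a,a'\in X(R)$ agree on the residue field and $x(a)=x(a')$ in $G(L)$, then $a=a'$.*

*Proof.* We may assume that $R$ is not a field. Choose a complete discrete valuation ring $V\supset R$ dominating $R$. Let $F$ be its fraction field and $N_V$ the Néron model of $G_F$ over $V$. The map $x-x(a)$ extends to $\xi:X_V\to N_V$, and $\xi(a)=\xi(a')=0$.

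Use $\ell_{x,a}$ as formal coordinates on $X_V$ along $a$. Use the logarithm as formal coordinates on $N_V$ along $0$; it is defined over $V$ because $V\supset\mathbb Q$. In these coordinates $\xi$ is a tuple of power series over $V$. By the definition of $\ell_{x,a}$, over $F$ this tuple is the linear isomorphism $\mathfrak n\otimes F\to\operatorname{Lie}N_V\otimes F$. So it is linear and injective.

As $V$ is complete, the coordinates identify the points of $X(V)$ congruent to $a$ with $\mathfrak m_V^{\oplus d}$, and $\xi$ is computed on these points by evaluating the series. Hence $a=a'$ in $X(V)$, and so in $X(R)$. ∎

**Proposition 5.3.** *If every point of $S$ lies in the image of a chart, then $G$ has a Néron model.*

*Proof.* Let $Y$ be the disjoint union of representatives of all isomorphism classes of charts.

*The map $Y\to\mathcal N$ is an epimorphism.* Let $T\in\mathrm{Sm}_S$ be affine, let $g\in\mathcal N(T)$, and let $t$ be a closed point of a fibre $T_s$. The extension $k(t)/k(s)$ is separable. So there are an affine étale $S$-scheme $V$ and a point $\sigma\in T(V)$ whose image contains $t$. After refining $V$, there is also a point $\tau\in X(V)$ for some chart $(X,x)$. Put
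$$X'=X\times_SV,\qquad x'=x-x(\tau)+g(\sigma).$$
Translation does not change the differential, so $(X',x')$ is a chart. The pair $(\tau,\sigma)$ gives a $V$-point of $X'\times_{\mathcal N}T$. By Lemma 5.1, $X'\times_{\mathcal N}T$ is therefore an étale neighbourhood of $t$ on which $g$ lifts to $Y$. The images of these neighbourhoods are open and contain all closed points of all fibres, so they cover $T$.

*The equivalence relation.* By Lemma 5.1, $Y\times_{\mathcal N}Y$ is represented on $\mathrm{Sm}_S$ by a scheme $Q$ whose two projections to $Y$ are étale. The iterated fibre products of $Q$ over $Y$ are smooth over $S$. So $Q\rightrightarrows Y$ is an étale groupoid in schemes, by Yoneda's lemma. Its unit section is an open immersion.

Let $q\in Q$ be a point such that the two maps $\operatorname{Spec}k(q)\to Y$ agree. By Lemma 5.2, the two projections agree on $\operatorname{Spec}\mathcal O_{Q,q}$, hence on an open neighbourhood $Q'$ of $q$. Since $Q'$ is smooth over $S$, the map $Q(Q')\to Y(Q')^2$ is injective. So $Q'$ lies in the unit section. The groupoid therefore has trivial stabilizers, and $Q$ is an étale equivalence relation.

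*The quotient.* The quotient $N=Y/Q$ is an algebraic space [St, 02WW]. It is smooth over $S$ and represents $\mathcal N$ on $\mathrm{Sm}_S$. The étale map $Y_K\to G$ is surjective, because $Y\to\mathcal N$ is an epimorphism and $G$ is the generic fibre of a smooth $S$-scheme. Since $Q_K=Y_K\times_GY_K$, we get $N_K=G$. By construction, the bijection $N(T)\to\mathcal N(T)$ is restriction to the generic fibre. ∎

## 6. Existence of charts

We keep the assumptions of §5. We obtain charts by exponentiating $\mathfrak n$ on an alteration of $S$ and then algebraizing. This is an algebraic counterpart of the integration of vertical vector fields used for Lagrangian fibrations (see [dCKS]).

We use two known theorems.

**(G)** *An abelian variety over the function field of a noetherian integral scheme extends to a semi-abelian scheme after a proper, surjective, generically finite base change.* This is Gabber's lemma [De, 1.6].

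**(N)** *If $\mathcal H$ is a semi-abelian scheme over a smooth projective curve over an algebraically closed field of characteristic zero, then $(\operatorname{Lie}\mathcal H)^\vee$ is nef.*

When the generic fibre is abelian, (N) is Griffiths' semipositivity theorem; see [Bo, Corollary 2.7] for an algebraic proof. The general case follows from this one. Indeed, the toric part of the generic fibre extends to a closed subtorus of $\mathcal H$ [FC, I.2.9], and the quotient is semi-abelian with abelian generic fibre. The Lie algebra of the torus becomes trivial on a finite cover, and an extension of nef bundles is nef.

**Lemma 6.1.** *There is a projective, surjective, generically finite morphism $S'\to S$, with $S'$ regular and integral with function field $K'$, such that $G_{K'}$ extends to a semi-abelian $S'$-scheme $\mathcal G'$.*

*Proof.* By (G), Chow's lemma and resolution of singularities [Te], we can choose such an $S'$ so that the toric part of $G_{K'}$ is split and the abelian quotient extends to a semi-abelian scheme $\mathcal P$. It remains to extend over $S'$ any extension of $\mathcal P_{K'}$ by $\mathbb G_m$.

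Such an extension is a line bundle $\mathcal L$ rigidified at $0$, together with an associative and commutative isomorphism of rigidified bundles $p_1^*\mathcal L\otimes p_2^*\mathcal L\simeq(p_1+p_2)^*\mathcal L$.

On each power $\mathcal P^n$, restriction to the generic fibre is an equivalence of groupoids of rigidified line bundles. It is essentially surjective because $\mathcal P^n$ is regular. It is fully faithful because every vertical divisor is pulled back from $S'$, and so is detected on the zero section. Hence the extension data extend. ∎

**Lemma 6.2.** *Every $v\in\mathfrak n$ defines a global section of $\operatorname{Lie}\mathcal G'$.*

*Proof.* We combine (N) with the argument for the negativity lemma of birational geometry.

Assume $v\neq0$. The image of $v:(\operatorname{Lie}\mathcal G')^\vee\to K'$ is a fractional ideal on $S'$. On its normalized blow-up $S''$ it generates an invertible sheaf $\mathcal O(-D)$, with $D$ a Cartier divisor. Since $S'$ is normal, it suffices to prove $D\ge0$.

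Let $A'$ be the integral closure of $A$ in $K'$. The projective birational map $S''\to\operatorname{Spec}A'$ is an isomorphism over each height one prime $p'$. Such a $p'$ lies over a height one prime $p$ of $A$. The group $N_p\otimes A'_{p'}$ maps to the Néron model of $G_{K'}$ over $A'_{p'}$. By Lemma 2.1, that model has the same Lie algebra as $\mathcal G'$ at $p'$. So $D$ has nonnegative coefficient at every such $p'$.

The sheaf $\mathcal O(-D)$ is a quotient of the pullback of $(\operatorname{Lie}\mathcal G')^\vee$. By (N), it is nef on every geometric fibre of $S''\to S$.

Choose an ample invertible fractional ideal on $S''$. After multiplying it by a nonzero element of $A$, we may write it as $\mathcal O(-H)$ with $H\ge0$. For every $n\geq 1$, the divisor $-nD-H$ is ample on the fibres by Kleiman's criterion. It is therefore ample [EGA, III, 4.7.1].

So $\mathcal O(-m(nD+H))$ is generated by global sections for some $m>0$. These sections are elements of $K'$ that are regular at all height one primes of $A'$, so they lie in $A'$. Hence $nD+H\ge0$ for every $n$, which gives $D\ge0$. ∎

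**Proposition 6.3.** *Every point $s\in S$ lies in the image of a chart.*

*Proof.* Let $v_1,\dots,v_d$ be a basis of $\mathfrak n$, and put $R=A[[t_1,\dots,t_d]]$. By Lemma 6.2, $\exp(\sum t_iv_i)$ defines compatible points of $\mathcal G'$ with values in $S'\otimes_AR/(t)^n$, for all $n$.

The scheme $S'\otimes_AR$ is proper over the $(t)$-adically complete noetherian ring $R$, and $\mathcal G'$ is separated and of finite type. By Grothendieck's algebraization theorem for morphisms [EGA, III, 5.4.1], these points come from one point
$$\varepsilon\in\mathcal G'(S'\otimes_AR).$$

Put $R_K=R\otimes_AK$. The generic fibre of $\varepsilon$ lies in $G(R_K\otimes_KK')$. Let $\gamma\in G(R_K)$ be its trace for the separable extension $K'/K$. Modulo $(t)^2$, the point $\gamma$ is the tangent vector $[K':K]\sum t_iv_i$.

Since $A$ is excellent, the map $A\to R$ is regular. By Popescu's theorem [St, 07GC], $R$ is a filtered colimit of smooth $A$-algebras. So there are a smooth affine $S$-scheme $T$, an $S$-morphism $\operatorname{Spec}R\to T$, and an element $g\in\mathcal N(T)$ that pulls back to $\gamma$.

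Reduction modulo $(t)$ gives a section $\sigma\in T(A)$. Reduction modulo $(t)^2$ gives tangent vectors $w_1,\dots,w_d\in\sigma^*\mathcal T_{T/S}$ with
$$dg(w_i)=[K':K]\,v_i .$$
The degree $[K':K]$ is a unit of $A$. So the $w_i$ span a direct summand of $\sigma^*\mathcal T_{T/S}$, which $dg$ maps isomorphically onto $\mathfrak n$.

Let $J$ be the ideal of $\sigma$. After shrinking $S$ around $s$, choose $f_1,\dots,f_r\in J$ lifting a basis of the annihilator of the $w_i$ in $J/J^2$. Their common zero scheme $X$ is smooth over $S$ at $\sigma(s)$, with relative tangent space spanned by the $w_i$. A small affine neighbourhood of $\sigma(s)$ in $X$, with the restriction of $g$, is a chart. ∎

Propositions 5.3 and 6.3 complete the proof of **Theorem C**. ∎

## 7. Consequences and counterexamples

Let $\pi:S'\to S$ be a finite surjection of normal noetherian integral schemes, with separable function field extension $K'/K$. Néron models over Dedekind schemes commute with Weil restriction [BLR, 7.6/6 and 10.1/4]. So for a semi-abelian variety $G'$ over $K'$,
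$$\mathfrak n_{\operatorname{Res}_{K'/K}G'}=\pi_*\mathfrak n_{G'}.\tag{2}$$

**Proof of Corollary D.** Reflexive sheaves on regular schemes of dimension at most $2$ are locally free. So are reflexive sheaves of rank one on locally factorial schemes. This gives cases 1 and 2. In case 3, functoriality makes $\mathfrak n_G$ a direct summand of the locally free sheaf $\mathfrak n_{G'}$.

In case 4 we may work étale locally, because $\mathfrak n_G$ commutes with étale base change. By Abhyankar's lemma, extracting roots of local equations of the branches of the divisor gives a finite flat cover $\pi:S'\to S$ on which $G[3]$ becomes constant. The scheme $S'$ is regular, and the reduced preimage of the divisor has normal crossings.

By Raynaud's criterion [SGA7, IX, 4.7], $G_{K'}$ has semi-abelian reduction in codimension one. On a regular $\mathbb Q$-scheme, an abelian scheme on the complement of a normal crossings divisor with this property extends to a semi-abelian scheme [FC, V.6.7]. Call this extension $\mathcal G'$. The inclusion and the trace $G\to\operatorname{Res}_{K'/K}G_{K'}\to G$ compose to multiplication by $[K':K]$. By (2), $\mathfrak n_G$ is a direct summand of the locally free sheaf $\pi_*\operatorname{Lie}\mathcal G'$. ∎

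**Example 7.1 (schemes do not suffice).** Let $N$ be the Néron model of $\mathbb G_m$ over $\mathbb A^2_{\mathbb R}$. The functions $f=x+iy$ and $\bar f=x-iy$ define conjugate morphisms $\mathbb A^2_{\mathbb C}\to N$. They send the origin $o$ to the same point of $N$.

If $N$ were a scheme, both would map a neighbourhood of $o$ into one affine open, and their equalizer would be closed in that neighbourhood. They agree on $\{y=0,\ x\ne0\}$, so they would agree at $o$. Then $f/\bar f$ would have trivial class in the stalk of $\Phi$, and would be a unit at $o$. This is false. So $N$ is not a scheme. In particular, Cornut's group scheme is not a Néron model over $\mathbb A^2_{\mathbb R}$.

**Example 7.2 (dimension three).** Let $P$ be a complex abelian surface with an ample line bundle $\mathcal L$, and let
$$S'=\operatorname{Spec}\bigoplus_{n\ge0}H^0(P,\mathcal L^n).$$
This is a normal threefold. It is not Cohen–Macaulay, because $H^1(P,\mathcal O_P)\neq0$. So for a Noether normalization $\pi:S'\to\mathbb A^3_{\mathbb C}$, the sheaf $\pi_*\mathcal O_{S'}$ is not locally free.

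Let $E$ be $\mathbb G_m$ or a complex elliptic curve, and put $G=\operatorname{Res}_{K'/K}E_{K'}$. By (2), $\mathfrak n_G\simeq\pi_*\mathcal O_{S'}$. Thus there are tori and abelian varieties with no Néron model over $\mathbb A^3_{\mathbb C}$.

**Example 7.3 (characteristic $p$).** Work over an algebraically closed field of characteristic $p$. Take an elliptic scheme $E$ over a smooth connected curve $C$, with ordinary generic fibre and a supersingular fibre at $c$. After a finite base change, $E$ has a section $P$ of order $p$. Necessarily $P(c)=0$. Shrink $C$ so that $P$ vanishes only at $c$.

Let $S=C\times C$, and let $H=E\times E$, an abelian scheme over $S$. Its section $Q=(P,P)$ vanishes only at $o=(c,c)$. Over $S\setminus\{o\}$, the quotient map $H\to H/\langle Q\rangle$ is an étale isogeny of abelian schemes. So for $G=H_K/\langle Q\rangle$, the sheaf $\mathfrak n_G=\operatorname{Lie}H$ is locally free.

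Suppose that $G$ has a Néron model $N$. The isogeny extends to a homomorphism $\phi:H\to N$ with $\phi(Q)=0$. The map $\operatorname{Lie}\phi$ is an isomorphism away from $o$, hence everywhere. So $\ker\phi$ is étale over $S$, and its two sections $Q$ and $0$ agree on an open set. But they agree only at $o$, a contradiction.

So Theorem C and Corollary D(1) fail in characteristic $p$. Since $H_K$ has a Néron model by Theorem A, Corollary D(3) fails there too.
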